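\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, stmaryrd, fullpage}

\newtheorem{theorem}{Theorem}[subsection]
\numberwithin{equation}{theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\def\AAA{\mathbb{A}}
\def\FF{\mathbb{F}}
\def\GG{\mathbb{G}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\gothm}{\mathfrak{m}}
\newcommand{\gotho}{\mathfrak{o}}
\newcommand{\gothp}{\mathfrak{p}}
\newcommand{\Gbar}{\overline{G}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\del}{\partial}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
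\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Swan}{Swan}
\DeclareMathOperator{\Trace}{Tr}

\begin{document}

\title{Wild covers of polydiscs and a wild Abhyankar lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Given a finite cover of an open subset of affine $n$-space over a
nonarchimedean field of residue characteristic $p$, we find a hypersurface
such that the inverse image of every polydisc avoiding it is a disjoint
union of polydiscs, each mapping by an isogeny on reductions. This yields
Herbrand functions and an exact conductor-discriminant formula along any
divisor in characteristic $p$, with no hypothesis on the residue extension.
We then extend Abhyankar's lemma to wild covers of any dimension and
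monodromy group: the normalization is toroidal wherever the discriminant has
no turning point. As an application, we answer a question of Kedlaya on the
singularities of clean covers of surfaces.
\end{abstract}

\section*{Introduction}

In \cite{kedlaya-swan2}, Kedlaya studied the Swan conductor as a function of
the divisor along which it is measured. On a surface, he called a point of
the boundary a turning point if this function behaves atypically there, and
he asked whether a finite \'etale cover without turning points extends to a
cover with mild singularities. For tame covers this is Abhyankar's lemma.
The purpose of this paper is to find the wild form of that lemma in all
dimensions, and to build the ramification theory behind it.

The starting point is a structure theorem in nonarchimedean geometry, valid
in both equal and mixed characteristic (Theorem~\ref{T:polydisc}). For any
finite cover of an open subset of $\AAA^n$, there is one hypersurface such
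that each polydisc missing it, whatever its center and radii, pulls back to
a disjoint union of polydiscs. On reductions, each of these maps by an
isogeny $\GG_a^n \to \GG_a^n$. For $n=1$, statements of this kind come from
the stable reduction of curves and Temkin's radialization theorem
\cite{temkin}. In higher dimension, wild covers have usually been approached
by fibering in curves, as in \cite[\S 7]{hubner-temkin}. Our proof uses
neither fibrations nor any form of resolution of singularities.

The polydiscs used by Abbes and Saito \cite{abbes-saito} to define
ramification groups in equal characteristic miss every hypersurface. Saito
\cite{saito} found an isogeny at the last ramification break of such a
cover; we obtain one at every radius $s$. If its infinitesimal kernel is
$\alpha_{q_1} \times \cdots \times \alpha_{q_n}$, then for a Galois cover of
degree $N$, the logarithmic discriminant and the Swan conductor of the
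regular representation are
\[
d = N \int_0^\infty \sum_{j=1}^n \Bigl(1 - \frac{1}{q_j(s)}\Bigr)\,ds,
\qquad
\Swan = N \int_0^\infty \Bigl(1 - \prod_{j=1}^n \frac{1}{q_j(s)}\Bigr)\,ds
\]
(Theorem~\ref{T:formula}). There are thus $n$ Herbrand functions in place of
one. The classical theory is known to extend to monogenic extensions
\cite{spriano} and to break down in general \cite[\S 4]{xiao-zhukov}, where
one had inequalities such as those of Hyodo \cite{hyodo}.

It is the discriminant which controls singularities. We show that $d$
satisfies an inequality of the type proved in \cite{kedlaya-swan2} for Swan
conductors, and that equality at a point forces the normalization to be
toroidal above that point (Theorem~\ref{T:abhyankar}). In particular, it is
smooth there if the branch divisor is. The cover need not be Galois, and
inseparable residue extensions are allowed. The closest earlier results we
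know are those of Kato \cite{kato} on clean characters and of Piltant
\cite{piltant} on surfaces.

Kedlaya's question has a positive answer when the residue extensions along
the boundary are separable, and also when the degree is less than $p^2$
(Theorem~\ref{T:clean}). The second condition is sharp: in every
characteristic there are clean covers with group $(\ZZ/p\ZZ)^2$ whose
singularities are neither rational nor log canonical
(Example~\ref{E:clean}).

Two limitations should be stated. Sections~\ref{sec:formula}
to~\ref{sec:clean} concern equal characteristic only. Also, we do not prove
that turning points of the discriminant can be removed by blowing up; by
Remark~\ref{R:resolution}, that would give every variety in characteristic
$p$ a smooth proper model.

\section{Homogeneous covers}

This section collects some valuation theory, and classifies the covers of
affine space which are invariant under translation. All valued fields in
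this paper have residue characteristic $p>0$.

\subsection{Orthogonal bases}

\begin{defn}
Let $(K,v)$ be a valued field and $L$ a reduced $K$-algebra of finite
dimension $N$. Write the characteristic polynomial of $e \in L$ as
$\sum_j \chi_j(e) Z^{N-j}$. The \emph{spectral valuation}
$w(e) = \min_{j \geq 1} v(\chi_j(e))/j$ is the minimum of the extensions of
$v$ to the factors of $L$. Its graded ring $\gr L$ is reduced. We write
$\ini(e)$ for the initial form of $e$. A basis of $L$ is \emph{orthogonal}
if its initial forms are linearly independent over $\gr K$.
\end{defn}

\begin{remark} \label{R:orthogonal}
We need two cases: $v$ is a monomial real valuation on a function field over
an algebraically closed field, or $v$ is the Gauss valuation on
$\Omega(T_1,\dots,T_n)$ for an algebraically closed valued field $\Omega$ of
any rank. In both, $K$ is defectless by the generalized stability theorem
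\cite[Theorem~1.1]{kuhlmann}. Thus $\gr L$ is the product of the graded
rings of the extensions of $v$, it has rank $N$, and orthogonal bases exist.
Computing in such a basis gives two facts.
\begin{enumerate}
\item[(a)]
The component of $\chi_j(e)$ of degree $j w(e)$ is $\chi_j(\ini(e))$.
\item[(b)]
For any trivialization of $\wedge^N L$, the quantity
$\sum_i w(e_i) - v(e_1 \wedge \cdots \wedge e_N)$ attains its maximum
exactly at the orthogonal bases.
\end{enumerate}
\end{remark}

\begin{defn}
If $L$ is \'etale over $K$, its \emph{logarithmic discriminant} is
\[
d(v) = v\bigl(\det \Trace(e_i e_j)\bigr) - 2 \sum_i w(e_i) \geq 0,
\]
for any orthogonal basis $e_1,\dots,e_N$. If $v$ has value group $\ZZ$, this
is the valuation of the usual discriminant minus $\sum f(e-1)$, where $e$
and $f$ run over the ramification indices and residue degrees.
\end{defn}

\subsection{Covers of affine space}

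Let $\kappa$ be an algebraically closed field of characteristic $p$, and put
$\kappa[T] = \kappa[T_1,\dots,T_n]$.

\begin{defn}
A finite $\kappa[T]$-algebra is \emph{additive} if each connected component
of its spectrum can be identified with $\GG_a^n$ so that the map to
$\Spec \kappa[T] = \GG_a^n$ is an isogeny, possibly inseparable.
\end{defn}

\begin{lemma} \label{L:homogeneous}
Let $C$ be a reduced, finite, torsion-free $\kappa[T]$-algebra. Suppose that
for a Zariski dense set of $c \in \kappa^n$, the translation
$T \mapsto T+c$ extends to a $\kappa$-algebra automorphism of $C$. Then $C$
is additive.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the group of automorphisms of $C$ extending translations.
Let $C_l$ be the space of $e \in C$ with $\deg \chi_j(e) \leq jl$ for all
$j$. It consists of sections of $\calO(l)$ on the normalization of $\PP^n$
in $C \otimes \kappa(T)$, so it has finite dimension. It is stable under
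$\Gamma$, and generates $C$ for $l$ large. Hence $\Gamma$ is a closed
subgroup of $\GL(C_l)$, acting algebraically on $\Spec C$.

The map $\Gamma \to \GG_a^n$ has finite kernel and dense image, so its
restriction to the reduced identity component $\Gamma^\circ$ is an isogeny.
The commutator and $p$-th power maps of $\Gamma^\circ$ take values in the
finite kernel, so they are trivial. A smooth connected commutative affine
$\kappa$-group killed by $p$ is a vector group \cite[Chapter~VII]{serre}.
This applies to $\Gamma^\circ$ and to its quotients by finite subgroup
schemes.

Every orbit of $\Gamma^\circ$ surjects onto $\GG_a^n$, so has dimension $n$.
The orbits are therefore closed, and are the irreducible components of
$\Spec C$. As $C$ is reduced, $\Spec C$ is their disjoint union as a scheme.
Choosing a point over $0$ identifies each orbit with a quotient of
$\Gamma^\circ$.
\end{proof}

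\begin{lemma} \label{L:graded}
Let $C$ be additive and $\QQ_{\geq 0}$-graded, with each $T_i$ of degree
$1$. Then each factor of $C$ has the form
$\kappa[\lambda_1^{1/q_1},\dots,\lambda_n^{1/q_n}]$, where the $\lambda_j$
form a basis of the linear forms in $T$ and the $q_j$ are powers of $p$.
\end{lemma}
\begin{proof}
Idempotents have degree $0$, so we may take $C$ to be a domain. Its fibre
over $0$ is then one point, so the isogeny is purely inseparable and $C$ is
a graded subring of some $\kappa[T^{1/q}]$. It is generated by $q$-th roots
of additive polynomials, and hence by their homogeneous components, which
have the form $\lambda^{p^i}$ with $\lambda$ linear and $i \in \ZZ$. Choose
a basis adapted to the flag of subspaces
$\{\lambda : \lambda^{1/p^i} \in C\}$.
\end{proof}

\section{Covers of polydiscs}

In this section we prove the structure theorem. We first treat polydiscs
which miss all hypersurfaces defined over the base field; these are versions
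of the generic discs of Dwork. Allowing valuations of arbitrary rank at this
stage lets us finish by compactness.

\setcounter{theorem}{0}
\begin{hypothesis} \label{H:cover}
Throughout this section, let $k$ be an algebraically closed field with a
real valuation, possibly trivial. Let $U = \{h_0 \neq 0\}$ be a nonempty
open subset of $\Spec k[x_1,\dots,x_n]$. Let $f: Y \to U$ be a finite
morphism with $Y$ reduced and $\calO(Y)$ free of rank $N$ over $\calO(U)$.
\end{hypothesis}

\subsection{Generic polydiscs}

\begin{defn}
Let $\Omega$ be an algebraically closed, nontrivially valued extension of
$k$, of any rank. Let $\gotho$, $\gothm$, $\kappa$ be its valuation ring,
maximal ideal and residue field. A \emph{polydisc} over $\Omega$ is a set
$B = \prod_i (a_i + \lambda_i \gotho)$ with $a_i \in \Omega$ and
$\lambda_i \in \Omega^\times$. Put
\[
T_i = (x_i - a_i)/\lambda_i, \qquad
R = (1 + \gothm[T])^{-1} \gotho[T], \qquad
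R_\Omega = R \otimes_\gotho \Omega.
\]
A polynomial $h$ has no zero on $B$ if and only if $h(a) \neq 0$ and
\begin{equation} \label{eq:unit}
h \in h(a)(1 + \gothm[T]);
\end{equation}
indeed, a polynomial over $\gotho$ with nonconstant reduction has a zero on
a suitable line. We call $B$ \emph{generic} if this holds for every nonzero
$h \in k[x]$.
\end{defn}

\begin{defn}
Suppose $h_0$ has no zero on $B$, and put
$A = \calO(Y) \otimes_{\calO(U)} R_\Omega$. Let $A^\circ$ be the subring on
which the spectral Gauss valuation is nonnegative. An \emph{additive model}
over $B$ is an $R$-subalgebra of $A$, spanned over $R$ by an
$R_\Omega$-basis of $A$, whose reduction modulo $\gothm$ is additive. Since
that reduction is reduced, an additive model necessarily equals $A^\circ$.
\end{defn}

\begin{remark} \label{R:first order}
An additive model is described by finitely many polynomials. They give a
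change of basis from a fixed basis of $\calO(Y)$, the multiplication table,
the isogenies, and the isomorphism on reductions, together with the required
inverses. Once their degrees are bounded, the existence of an additive model
is a first-order condition on $(a,\lambda)$ in the language of valued
fields, with parameters in $k$. The theory of algebraically closed
nontrivially valued fields is model complete \cite{robinson}, so this
condition is unaffected by enlarging $\Omega$.
\end{remark}

\begin{prop} \label{P:generic}
There is an additive model over every generic polydisc.
\end{prop}
\begin{proof}
Enlarge $\Omega$, and multiply the $\lambda_i$ by units whose residues are
algebraically independent over the old residue field. This does not change
the problem, and ensures that
\begin{equation} \label{eq:gauss}
v\Bigl(\sum_I h_I(a) \lambda^I\Bigr) = \min_I v\bigl(h_I(a) \lambda^I\bigr)
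\qquad (h_I \in k[x]).
\end{equation}
In particular, the $a_i$ and $\lambda_i$ are algebraically independent over
$k$. By Remark~\ref{R:first order}, we may now replace $\Omega$ by the
algebraic closure of $k(a,\lambda)$; its valuation is nontrivial because
$v(\lambda_i) > v(a_i)$.

For $c \in k^n$ with integral coordinates, let $\sigma_c$ be the
$k(\lambda)$-automorphism of $k(a,\lambda)$ with
$a_i \mapsto a_i + c_i \lambda_i$. By \eqref{eq:unit} and \eqref{eq:gauss},
$\sigma_c(g) \in g(1+\gothm)$ for all $g$. So $\sigma_c$ preserves the
valuation and acts trivially on the residue field. Extend it to an
automorphism of the valued field $\Omega$. The decomposition group surjects
onto the automorphism group of the residue extension, so we may choose the
extension to act trivially on $\kappa$. Let $\sigma_c$ act on $A$ through
$\Omega$, fixing $\calO(Y)$. Then $\sigma_c(T) = T - c$, and $\sigma_c$
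preserves $R$ and $A^\circ$.

Put $C = A^\circ/\gothm A^\circ$. By Remark~\ref{R:orthogonal}, the
reduction of $A \otimes \Omega(T)$ is a reduced $\kappa(T)$-algebra of
dimension $N$. It contains $C$, and clearing denominators shows that it is
spanned by $C$. The characteristic polynomials of elements of $A^\circ$ have
coefficients in $R$, so $C$ is integral, hence finite, over $\kappa[T]$. The
$\sigma_c$ act $\kappa$-linearly on $C$ and cover a dense set of
translations. By Lemma~\ref{L:homogeneous}, $C$ is additive. In particular
it is flat, hence free, over $\kappa[T]$.

Lift a basis of $C$ to $e_1,\dots,e_N \in A^\circ$, and put
$M = \bigoplus_i Re_i$. It remains to prove that $M = A^\circ$. Choose
$g \in \gotho[T]$ with nonzero reduction such that
$gA \subseteq M \otimes_\gotho \Omega$. The $e_i$ are orthogonal of
valuation $0$, so $gA^\circ = M \cap gA$. Hence $M/gA^\circ$ is flat over
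$\gotho$. A finite $\gotho[T]$-module which is flat over $\gotho$ is
finitely presented \cite[Tag~053E]{stacks}, and the same follows for $R$ by
localizing. So $A^\circ$ is finitely generated over $R$. As
$A^\circ = M + \gothm A^\circ$ and $\gothm R$ lies in the Jacobson radical
of $R$, Nakayama's lemma applies.
\end{proof}

\subsection{Uniformity}

\begin{theorem} \label{T:polydisc}
Under Hypothesis~\ref{H:cover}, there is a nonzero multiple $h \in k[x]$ of
$h_0$ with the following property. Let $\Omega$ be any algebraically closed
extension of $k$, complete for a nontrivial real valuation extending that of
$k$. Let $B$ be any polydisc over $\Omega$ on which $h$ has no zero. Then
the affinoid $f^{-1}(B)$ is a disjoint union of closed unit polydiscs, and
in suitable coordinates on each of them, the reduction of $f$ is an isogeny
$\GG_a^n \to \GG_a^n$.
\end{theorem}
\begin{proof}
We first find $h$ such that each such $B$ has an additive model. If there is
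none, choose for every nonzero multiple $h$ of $h_0$ a polydisc $B_h$ over a
field $\Omega_h$, missing the zeros of $h$ and having no additive model.
Choose an ultrafilter containing the set of multiples of $g$ for each
nonzero $g \in k[x]$. The ultraproduct of the $B_h$ is a generic polydisc
over the ultraproduct of the $\Omega_h$. It has an additive model by
Proposition~\ref{P:generic}. By Remark~\ref{R:first order} and the theorem
of \L o\'s, so does some $B_h$, a contradiction.

Now extend scalars in an additive model along
$R \to \gotho\langle T \rangle$. We obtain a formal model of $f^{-1}(B)$,
finite free over $\gotho\langle T \rangle$, with additive reduction. After
lifting idempotents, consider one factor $\mathfrak{A}$, with reduction
$\kappa[u_1,\dots,u_n]$. Lifting the $u_j$ gives an isometric map
$\gotho\langle u \rangle \to \mathfrak{A}$. Its image contains the finitely
many topological generators of $\mathfrak{A}$ modulo some
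$\varpi \in \gothm$, so it is surjective by completeness.
\end{proof}

\begin{remark}
Avoiding the branch locus is not enough. In characteristic $p$, the \'etale
cover $y^p - y = x^{p+1}$ has reduction of positive genus over the unit
disc.
\end{remark}

\section{Conductors and discriminants}
\label{sec:formula}

We now apply Theorem~\ref{T:polydisc} to the polydiscs which define the
ramification filtration along a divisor.

\setcounter{theorem}{0}
\begin{hypothesis} \label{H:divisor}
From now on, $k$ is algebraically closed of characteristic $p$, with the
trivial valuation. In this section, $K = k(x_1,\dots,x_n)$, $v$ is the
$x_1$-adic valuation, and $L/K$ is a separable extension of degree $N$,
realized by a finite \'etale morphism $f: Y \to U$.
\end{hypothesis}

\subsection{Herbrand functions}

\begin{defn}
Embed $(K,v)$ in a complete algebraically closed field $\Omega$ with value
group $\RR$, and let $a \in \Omega^n$ be the image of $x$. For $s>0$, put
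\[
B_s = \{\xi : v(\xi_i/a_i - 1) \geq s \quad (i=1,\dots,n)\}.
\]
This polydisc is generic, because $v(\sum c_I a^I) = \min v(c_I a^I)$ for
$c_I \in k$. For $y \in f^{-1}(a)$, let $D_s(y)$ be the component of
$f^{-1}(B_s)$ containing $y$. By Theorem~\ref{T:polydisc}, it is a polydisc
mapping by an isogeny on reductions.

This isogeny is a matrix over the twisted polynomial ring $\kappa[F]$. Over
the noncommutative discrete valuation ring $\kappa\llbracket F \rrbracket$,
it has a Smith normal form $u_j \mapsto u_j^{q_j}$, with
$q_1 \geq \cdots \geq q_n$. We call the $q_j = q_j(y,s)$ the \emph{Herbrand
exponents}. They are determined by the local ring $\kappa[u]/(u_j^{q_j})$ of
the fibre. The \emph{Herbrand functions} are
$\psi_j(s) = \int_0^s q_j(y,\sigma)^{-1}\,d\sigma$; these make sense by the
next lemma.

Finally, let $J_y(s)$ be the valuation at $y$ of $\det(\del T/\del u)$,
where $T$ and $u$ are unit polydisc coordinates on $B_s$ and $D_s(y)$.
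\end{defn}

\begin{lemma} \label{L:derivative}
For $s' > s$, we have $0 \leq J_y(s) - J_y(s') \leq n(s'-s)$. If $s'-s$ is
small enough in terms of $s$, then $q_j(y,s') = q_j(y,s)$, the degree of
$D_{s'}(y) \to B_{s'}$ is $\prod_j q_j$, and
\[
J_y(s) - J_y(s') = (s'-s) \sum_j (1 - 1/q_j).
\]
\end{lemma}
\begin{proof}
Center the coordinates $u$ at $y$. Let $\iota \geq 0$ be the valuation of
the Jacobian of the inclusion $D_{s'}(y) \to D_s(y)$. The chain rule gives
$J_y(s) - J_y(s') = n(s'-s) - \iota$. The ball $v(u_j) \geq s'-s$ is
contained in $D_{s'}(y)$, so $\iota \leq n(s'-s)$. This proves the first
claim.

Choose a coefficient field $\kappa \subset \gotho$. The map $u \mapsto T$ is
congruent to its reduction modulo some $\varpi \in \gothm$. Put the
reduction in Smith normal form, using invertible additive power series over
$\kappa$. These act on the open unit polydiscs and preserve the balls
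centered at $0$. In the new coordinates, $T_j \equiv u_j^{q_j}$ modulo
$\varpi$. For $0 < s'-s < v(\varpi)$, the component $D_{s'}(y)$ is therefore
defined by $v(u_j) \geq (s'-s)/q_j$. Hence $\iota = (s'-s)\sum_j 1/q_j$, and
the remaining claims follow.
\end{proof}

\begin{defn}
The point $y$ defines an extension of $v$ to $L$. Choose a uniformizer $y_1$
for it, and units $y_2,\dots,y_n$ lifting a separating transcendence basis
of its residue field. The \emph{logarithmic different} $\delta_y$ is the
valuation of $\det(\del \log x_i/\del \log y_j)$. The discriminant of a
finite flat complete intersection is the norm of its Jacobian, so
$d(v) = \sum_y \delta_y$.
\end{defn}

\begin{lemma} \label{L:limit}
We have $J_y(s) \to \delta_y$ as $s \to 0^+$, and $J_y(s) = 0$ for $s$
large.
\end{lemma}
\begin{proof}
Each nonzero element of $L$ is an invertible function on the polydisc
$D_s(y)$, so has constant valuation there. Applying this to the $y_j$ shows
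that $\det(\del \log y_j/\del u)$ has nonnegative valuation. By the chain
rule, $J_y(s) + ns \geq \delta_y$.

Next take an orthogonal basis $e_i$ of $L$, and scalars $c_i \in \Omega$
with $v(c_i) = w(e_i)$. The functions $e_i/c_i$ lie in the formal model of
$f^{-1}(B_s)$. Their discriminant at $a$ has valuation $d(v)$, while that of
the model has valuation $\sum_y J_y(s)$. So
$\sum_y J_y(s) \leq \sum_y \delta_y$, which gives the limit. For $s$ large,
$D_s(y) \to B_s$ is an isomorphism because $f$ is \'etale.
\end{proof}

\subsection{The conductor-discriminant formula}

\begin{defn}
Let $\Swan(v)$ be the logarithmic Abbes--Saito conductor at $v$ of the
permutation representation of $L/K$. For rational $s>0$, the orbits of the
$s$-th logarithmic ramification group on $f^{-1}(a)$ correspond to the
connected components of $f^{-1}(B_s)$; see \cite[\S 1]{saito} or
\cite{xiao}. Thus
\begin{equation} \label{eq:swan}
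\Swan(v) = \int_0^\infty \bigl(N - \#\pi_0(f^{-1}(B_s))\bigr)\,ds.
\end{equation}
By the main theorem of \cite{xiao}, this is also the differential Swan
conductor used in \cite{kedlaya-swan2}.
\end{defn}

\begin{theorem} \label{T:formula}
Under Hypothesis~\ref{H:divisor}, we have
$\delta_y = \sum_j \lim_{s \to \infty} (s - \psi_j(s))$ for each
$y \in f^{-1}(a)$, and
\[
d(v) = \sum_{y} \int_0^\infty \sum_{j=1}^n
\Bigl(1 - \frac{1}{q_j(y,s)}\Bigr) ds, \qquad
\Swan(v) = \sum_{y} \int_0^\infty
\Bigl(1 - \prod_{j=1}^n \frac{1}{q_j(y,s)}\Bigr) ds.
\]
\end{theorem}
\begin{proof}
By Lemma~\ref{L:derivative}, $J_y$ is Lipschitz with right derivative
$-\sum_j (1-1/q_j)$. Integrating and using Lemma~\ref{L:limit} gives the
formulas for $\delta_y$ and $d(v)$. The number of components of
$f^{-1}(B_s)$ is $\sum_y 1/\deg(D_s(y)/B_s)$. Each of these degrees is
nonincreasing in $s$, and by Lemma~\ref{L:derivative} it equals
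$\prod_j q_j$ away from its finitely many jumps. Now apply \eqref{eq:swan}.
\end{proof}

\begin{cor} \label{C:compare}
For any finite separable extension of an $n$-dimensional function field over
$k$, and any divisorial valuation $v$,
\[
\Swan(v) \leq d(v) \leq n \Swan(v).
\]
The first inequality is an equality if every orbit of wild inertia in the
permutation representation has at most $p$ elements.
\end{cor}
\begin{proof}
The completion at $v$ is unramified over the completion of a field as in
Hypothesis~\ref{H:divisor}, and passing to this smaller base multiplies both
invariants by the same degree. By Krasner's lemma, we may thus assume
Hypothesis~\ref{H:divisor}. For $0 < \epsilon_j \leq 1$ we have
$1 - \prod \epsilon_j \leq \sum (1-\epsilon_j) \leq n(1 - \prod \epsilon_j)$,
with equality on the left exactly when at most one $\epsilon_j$ differs from
$1$. The condition on orbits gives $\prod_j q_j \leq p$.
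\end{proof}

\section{Variation of the discriminant}

In this section we prove the wild Abhyankar lemma. We degenerate a cover to
its graded ring, read off that ring in codimension one from the
discriminant, and use Frobenius to control the remaining codimensions.

\subsection{Filtered lattices}

\begin{hypothesis} \label{H:filtered}
In this subsection, $R$ is the local ring of a smooth variety over an
algebraically closed field at a closed point. The elements $t_1,\dots,t_r$
are part of a regular system of parameters, and $S = R/(t_1,\dots,t_r)$. We
let $v$ be the monomial valuation centered at $(t_1,\dots,t_r)$ with
$v(t_i) = a_i > 0$, so that $\gr R = S[t]$. Assume that the $a_i$ are either
all equal to $1$, or linearly independent over $\QQ$. In the second case we
identify the degree $\langle \theta, a \rangle$ with $\theta \in \QQ^r$. Let
$L$ be a reduced algebra of dimension $N$ over $\Frac R$.
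\end{hypothesis}

\begin{defn}
A \emph{lattice} is a finite $R$-submodule $M$ of $L$ which spans $L$. For a
basis $e$ of $L$, let $\det_M(e)$ be the ratio of
$e_1 \wedge \cdots \wedge e_N$ to a generator of the reflexive hull of
$\wedge^N M$. The \emph{index} of a sublattice $M'$ is $\det_M/\det_{M'}$;
it is a unit exactly when $M' = M$ in codimension one. We use the same terms
over $S[t]$. For any monomial valuation $v'$ centered on $R$, with spectral
valuation $w'$, put
\begin{equation} \label{eq:c}
c(M,v') = \max_e \Bigl\{ \sum_i w'(e_i) - v'({\det}_M(e)) \Bigr\}.
\end{equation}
By Remark~\ref{R:orthogonal}, the maximum is attained exactly at the
orthogonal bases.
\end{defn}

\begin{lemma} \label{L:det}
For any lattice $M$, the $S[t]$-module $\gr M$ is finite and torsion-free of
rank $N$. For any orthogonal basis $e$, we have
$\ini(\det_M(e)) = \det_{\gr M}(\ini(e))$ up to a unit.
\end{lemma}
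\begin{proof}
After scaling, $\gr M$ lies in the integral closure of $S[t]$ in $\gr L$,
which is finite. Lifts of homogeneous generators of $\gr M$ generate $M$
together with its filtration, by successive approximation and the
Artin--Rees lemma. Repeating this for kernels, we lift a finite graded free
resolution of $\gr M$ to a filtered free resolution of $M$. We may assume
$e_i \in M$, and form the cone of the map $R^N \to M$ given by $e$. Then
$\det_M(e)$ is an alternating product of minors of its differentials. These
minors can be chosen nonzero in the graded complex, where they compute
$\det_{\gr M}(\ini(e))$.
\end{proof}

The next lemma is a variant of the argument by which Fedder and Watanabe
\cite{fedder-watanabe} deform $F$-rational singularities.

\begin{lemma} \label{L:lift}
Let $(M_\alpha)$ be a finite family of reflexive lattices. Suppose that for
each $\alpha$, a map $\phi$ of the form $e \mapsto t^I e^p$, with
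$I \in \ZZ^r$, carries $M_\alpha$ into a member of the family. Let
$\Mbar_\alpha$ be the reflexive hull of $\gr M_\alpha$. Suppose that each
$\Mbar_\alpha$ is free, and that for each nonzero homogeneous $g \in S[t]$,
the map $g\phi^j: \Mbar_\alpha \to F^j_* \Mbar_{\alpha'}$ is split injective
for $j$ large. Then $\gr M_\alpha = \Mbar_\alpha$ for all $\alpha$.
\end{lemma}
\begin{proof}
We first make the weights rational. If the $a_i$ are independent, choose
generators of each filtered module $M_\alpha$. Also choose lifts of finitely
many generating relations of $\gr M_\alpha$, and filtered expressions for
the images of the generators under $\phi$. For $a' \in \QQ^r$ close to $a$,
give a generator of degree $\theta$ the weight $\langle \theta, a' \rangle$.
The chosen relations and expressions keep their initial forms. The new
graded module is thus a quotient of $\gr M_\alpha$ of the same rank, so it
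equals $\gr M_\alpha$, with the same $\phi$. After scaling, we may assume
all filtrations are indexed by $\ZZ$.

Let $R'$ be the extended Rees algebra of $R$, with parameter $\tau$. It is
regular, since $R'/\tau = S[t]$ and $R'[1/\tau] = R[\tau^{\pm 1}]$. The Rees
modules $M'_\alpha$ are reflexive, since $M_\alpha$ is reflexive and
$M'_\alpha/\tau = \gr M_\alpha$ is torsion-free.

If the claim fails, localize at a generic point $\gothp$ of the union of the
supports of the $\Mbar_\alpha/\gr M_\alpha$. This prime is homogeneous, and
$\dim R'_\gothp \geq 3$. By local duality and reflexivity,
$H^2_\gothp(M'_\alpha)$ has finite length. We have an exact sequence
\[
0 \to (\Mbar_\alpha/\gr M_\alpha)_\gothp \to H^2_\gothp(M'_\alpha)
\xrightarrow{\ \tau\ } H^2_\gothp(M'_\alpha) \to H^2_\gothp(\Mbar_\alpha).
\]
The images of the last maps are carried into one another by $\phi$, and are
all killed by a single nonzero homogeneous $g$. As $g\phi^j$ is injective on
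local cohomology for $j$ large, these images vanish. So $\tau$ is surjective
on a module of finite length. Hence $H^2_\gothp(M'_\alpha) = 0$ for all
$\alpha$, a contradiction.
\end{proof}

\subsection{Tangent cones}

\begin{hypothesis}
In this subsection, $Z$ is a smooth irreducible $k$-variety of dimension
$m$, and $Z'$ is its normalization in a finite field extension $F'$ of
$F = k(Z)$, possibly inseparable. For a point $x$ of $Z$ over an
algebraically closed field, we extend scalars to that field. We then let
$S'_x$ be the semilocal ring of $Z'$ over $x$, and put $C_x = \gr S'_x$ for
the spectral valuation of $\ord_x$.
\end{hypothesis}

\begin{defn}
We say $Z' \to Z$ is in \emph{normal form with exponents $q_1,\dots,q_m$} at
a point if there are regular parameters $u_j$ upstairs and $z_j$ downstairs
such that
\[
z_j = u_j^{q_j} + (\text{terms of weight} > 1),
\]
where $u_j$ has weight $1/q_j$. Normal form holds at every point over $x$ if
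and only if each factor of $C_x$ has the shape given in
Lemma~\ref{L:graded}.
\end{defn}

\begin{lemma} \label{L:generic cone}
There are powers $q_1,\dots,q_m$ of $p$ such that $Z' \to Z$ is in normal
form with these exponents over all geometric points of a dense open subset
of $Z$.
\end{lemma}
\begin{proof}
Using \'etale coordinates, we may take $Z$ open in $\AAA^m$. Let $\kappa$ be
an algebraic closure of $F$, and let $\xi \in Z(\kappa)$ be the tautological
point. Let $\Omega$ be an algebraic closure of $\kappa((\epsilon))$. The
polydisc $\xi + \epsilon \gotho^m$ is generic. The tensor product filtration
on $S'_\xi \otimes_\kappa \Omega$ has the reduced graded ring
$C_\xi \otimes \kappa[\epsilon^\QQ]$, so it is spectral. Hence the reduction
of the cover over this polydisc is $C_\xi$. By Proposition~\ref{P:generic}
and Lemma~\ref{L:graded}, normal form holds over $\xi$. The points over
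$\xi$ are conjugate, so they have the same exponents. Normal form is a
condition on a finite jet, so it spreads out.
\end{proof}

We call these the \emph{generic exponents}, and put
\[
\mu(F'/F) = [F':F] \sum_{j=1}^m (1 - 1/q_j).
\]
When normal form holds with the generic exponents over $x$, the monomials
$\prod u_j^{i_j}$ with $0 \leq i_j < q_j$ give an orthogonal basis, and so
$c(S'_x, \ord_x) = \mu(F'/F)/2$.

\begin{prop} \label{P:stratum}
For every $x \in Z(k)$, we have $c(S'_x,\ord_x) \geq \mu(F'/F)/2$. If
equality holds, then $Z' \to Z$ is in normal form with the generic exponents
over $x$; in particular $S'_x$ is regular.
\end{prop}
\begin{proof}
Let $V$ be the local ring of a smooth curve, with uniformizer $\sigma$.
Choose $\xi: \Spec V \to Z$ sending the closed point to $x$ and the generic
point into the open set of Lemma~\ref{L:generic cone}. Let $M$ be the
semilocal ring of $Z' \times \Spec V$ over $(x,0)$, filtered using the order
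$v$ of vanishing along the graph of $\xi$. Put $H = \gr M$. After replacing
the curve by a finite cover, we may assume that $H \otimes \Frac V$ is a
product of rings
$(\Frac V)[\lambda_1^{1/q_1},\dots,\lambda_m^{1/q_m}]$. We may also assume
that in each factor the $\lambda_j$ form a $V$-basis of linear forms, as
they need only be adapted to a flag. The normalization $\overline{H}$ of $H$
is then the product of the rings
$V[\lambda_1^{1/q_1},\dots,\lambda_m^{1/q_m}]$, and $c(M,v) = \mu(F'/F)/2$.

Choose $e_i \in M$ whose initial forms give a basis of $H$ at the prime
$(\sigma)$. By Lemma~\ref{L:det}, $\ini(\det_M(e))$ is not divisible by
$\sigma$. So setting $\sigma = 0$ does not change the order of $\det_M(e)$.
It does not decrease spectral valuations, as one sees from characteristic
polynomials. Now \eqref{eq:c} gives the inequality.

Suppose equality holds. Then the specializations of the $e_i$ keep their
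valuations and are orthogonal. So the ring homomorphism $H/\sigma \to C_x$
is generically an isomorphism. In particular $H/\sigma$ is generically
reduced, so $H = \overline{H}$ at $(\sigma)$. Thus $\overline{H}/\sigma$ is
the normalization of $C_x$. By Lemma~\ref{L:det}, the index of $C_x$ in it
has degree $c(S'_x,\ord_x) - \mu(F'/F)/2 = 0$. Hence $\overline{H}/\sigma$
is the reflexive hull of $C_x$. It is free, and it is a product of
polynomial rings, so the splitting hypothesis of Lemma~\ref{L:lift} holds.
That lemma gives $C_x = \overline{H}/\sigma$.
\end{proof}

\subsection{The wild Abhyankar lemma}

\begin{hypothesis} \label{H:abhyankar}
Let $X$ be a smooth irreducible $k$-variety and $D$ a strict normal
crossings divisor. Let $Y$ be the normalization of $X$ in a finite \'etale
cover of $X \setminus D$ of degree $N$, with function algebra $L$. Let
$x \in D$ be a closed point, and let $D_1,\dots,D_r$ be the components
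through $x$. Let $Z$ be the component of their intersection containing $x$,
and put $F = k(Z)$. Choose parameters $t_1,\dots,t_r,z_1,\dots,z_m$ at $x$
with $D_i = \{t_i = 0\}$.
\end{hypothesis}

\begin{defn}
For $a \in \RR_{>0}^r$ and $b \geq 0$, let $v_{a,b}$ be the monomial
valuation with $t_i \mapsto a_i$ and $z_j \mapsto b$. Write $d(D_i)$ for
$d(\ord_{t_i})$. Suppose the $a_i$ are linearly independent over $\QQ$. Each
extension $\nu$ of $v_{a,0}$ to $L$ has a residue field $F_\nu$, and a value
group $\Lambda_\nu \subset \QQ^r$ containing $\ZZ^r$ with some index
$e_\nu$. Put
\[
\ell(a) = \sum_\nu e_\nu\, \mu(F_\nu/F).
\]
This does not depend on the point $x$ of $Z$.
\end{defn}

\begin{defn}
We say $Y$ is \emph{standard over $x$} if for each $y$ over $x$, the
following hold.
\begin{enumerate}
\item[(a)]
For some group $\Lambda \subset \QQ^r$ containing $\ZZ^r$ with finite index,
there is an isomorphism
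\[
\widehat{\calO}_{Y,y} \cong
k\llbracket \Lambda \cap \QQ_{\geq 0}^r \rrbracket
\llbracket u_1,\dots,u_m \rrbracket
\]
taking $t_i$ to a unit times the monomial given by the $i$-th basis vector.
\item[(b)]
The reduced inverse image of $Z$ is in normal form over $Z$ at $y$, with the
generic exponents.
\end{enumerate}
By (a), $Y$ is then toroidal at $y$: it is formally the quotient of a smooth
variety by a finite diagonalizable group scheme. It is smooth at $y$ if
$r=1$.
\end{defn}

\begin{theorem} \label{T:abhyankar}
Under Hypothesis~\ref{H:abhyankar}, fix $a \in \RR_{>0}^r$ with linearly
independent entries. There is a neighborhood $\mathcal{U}$ of $(a,0)$ in
$\RR_{>0}^r \times \RR_{\geq 0}$ with the following properties.
\begin{enumerate}
\item[(a)]
For all $(a',b) \in \mathcal{U}$,
\begin{equation} \label{eq:main}
d(v_{a',b}) \leq a'_1 d(D_1) + \cdots + a'_r d(D_r) - \ell(a)\, b.
\end{equation}
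\item[(b)]
If equality holds at one point of $\mathcal{U}$ with $b>0$, then $Y$ is
standard over $x$.
\item[(c)]
Conversely, if $Y$ is standard over $x$, then equality holds for every
$a' \in \RR_{>0}^r$ and all sufficiently small $b$.
\end{enumerate}
\end{theorem}

When these equivalent conditions fail, we call $x$ a \emph{turning point of
the discriminant}.

\begin{proof}
Put $R = \calO_{X,x}$ and $S = \calO_{Z,x}$, and let $A$ be the integral
closure of $R$ in $L$. The discriminant $\Delta$ of $A$ is a unit times a
monomial in the $t_i$, and $d(v') = v'(\Delta) - 2c(A,v')$. Writing
$c_i = c(A,\ord_{t_i})$, we see that \eqref{eq:main} is equivalent to
\[
c(A,v_{a',b}) \geq \sum_i a'_i c_i + \tfrac12 \ell(a)\, b.
\]
We filter by $v_{a,0}$. Put $G = \gr A$, and let $\Gbar$ be the integral
closure of $S[t]$ in $\gr L$.

\emph{Step 1: passage to $G$.}
For $\epsilon \in \gr L$ homogeneous of degree $\theta$, each nonzero
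$\chi_j(\epsilon)$ has the form $s_j t^{j\theta}$ with $s_j \in F$. Put
$\beta(\epsilon) = \min_{j \geq 1} \ord_x(s_j)/j$. For one $\theta$ in each
class modulo $\ZZ^r$, choose an $F$-basis of $(\gr L)_\theta$ which is
orthogonal for $\beta$; one is constructed in Step 3. Scale these elements
into $G$, and lift them to $e_1,\dots,e_N \in A$. Let $\theta^{(l)}$ be the
degree of $\ini(e_l)$. By Lemma~\ref{L:det}, we can write
$\ini(\det_A(e)) = \det_G(\ini(e)) = s t^I$. Put
\[
\gamma = \sum_l \theta^{(l)} - I, \qquad
c' = \sum_l \beta(\ini(e_l)) - \ord_x(s).
\]
If $g \in R$ has initial form $s't^{I'}$, then
$v_{a',b}(g) = \langle I',a' \rangle + b \ord_x(s')$ for $(a',b)$ near
$(a,0)$. Apply this to $\det_A(e)$ and to the $\chi_j(e_l)$. By
Remark~\ref{R:orthogonal}(a) and \eqref{eq:c}, there is a neighborhood
$\mathcal{U}$ on which
\[
c(A,v_{a',b}) \geq \langle \gamma, a' \rangle + c' b.
\]
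For (a) and (b), it now suffices to show that $\gamma_i \geq c_i$ and
$c' \geq \ell(a)/2$, and that $Y$ is standard if all of these are
equalities.

\emph{Step 2: the directions $t_i$.}
For $\theta \in \QQ^r$, let $A(\theta)$ be the reflexive lattice of elements
of $A[(t_1 \cdots t_r)^{-1}]$ whose spectral valuation for $\ord_{t_i}$ is
at least $\theta_i$ for all $i$. Let $\Gbar(\theta)$ be the part of
$\Gbar[(t_1 \cdots t_r)^{-1}]$ in degrees $\geq \theta$. Characteristic
polynomials show that $\gr A(\theta) \subseteq \Gbar(\theta)$. Since $G$ is
reduced, its spectral valuation for $\ord_{t_i}$ is given by the $i$-th
component of the degree, and so $\gamma_i = c(G,\ord_{t_i})$.

Localize at $(t_i)$. For $M = A$ or $G$ and $\eta \geq 0$, let
$\rho_M(\eta)$ be the colength in $M$ of the elements of spectral valuation
at least $\eta$. Lemma~\ref{L:det} and the inclusion above give
$\rho_A \geq \rho_G$. If an orthogonal basis of the localization of $M$ has
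valuations $\eta_1,\dots,\eta_N$, then
\[
\rho_M(\eta) = \sum_l \max\{0, \lceil \eta - \eta_l \rceil\}, \qquad
\int_u^{u+1} \rho_M = N(u+1) - c(M,\ord_{t_i}) \quad (u \gg 0).
\]
Hence $\gamma_i \geq c_i$.

If equality holds, then $\rho_A(\eta) = \rho_G(\eta)$ for $\eta$ large. Now
$\rho_G(\eta+1) \leq \rho_G(\eta) + N$, whereas
$\rho_A(\eta+1) = \rho_A(\eta) + N$ because $A$ is normal. So
$\rho_G = \rho_A$ everywhere. In particular $\rho_G(1) = N$, which says that
$G = \Gbar$ at $(t_i)$.

\emph{Step 3: the directions $z_j$.}
Let $S_\nu$ be the integral closure of $S$ in $F_\nu$, and write
$\pi: \Spec S_\nu \to \Spec S$. For $\theta \in \Lambda_\nu$, choose a
nonzero $\epsilon \in \gr_\nu L$ of degree $\theta$. Write
$\epsilon^{e_\nu} = g t^{e_\nu \theta}$ with $g \in F_\nu$, and put
$E_{\nu,\theta} = \mathrm{div}(g)/e_\nu$. The corresponding piece of
$\Gbar[(t_1 \cdots t_r)^{-1}]$ consists of the $\epsilon h$ with
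$\mathrm{div}(h) \geq \lceil -E_{\nu,\theta} \rceil$.

By approximation, $F_\nu$ has an orthogonal basis $h_l$ for $\ord_x$, each
member of which is very small at all but one extension of $\ord_x$. The
$\epsilon h_l$ are then orthogonal for $\beta$, and
$\sum_l \beta(\epsilon h_l) = \sum_l \beta(h_l) + \ord_x(\Norm g)/e_\nu$.
Let $s_0 t^{I_0}$ be the index of $G$ in $\Gbar$. Summing, we obtain
\[
c' = \ord_x(s_0) + \sum_\nu \sum_{\theta \in \Lambda_\nu/\ZZ^r}
\Bigl( c(S_\nu,\ord_x) +
\mult_x \pi_*\bigl(E_{\nu,\theta} + \lceil -E_{\nu,\theta} \rceil\bigr)
\Bigr).
\]
The divisors here are effective, so Proposition~\ref{P:stratum} gives
$c' \geq \ell(a)/2$. Equality holds exactly when $s_0$ is a unit, all
$E_{\nu,\theta}$ are integral, and all $S_\nu$ are in normal form with the
generic exponents.

\emph{Step 4: the case of equality.}
Now each $S_\nu$ is regular and semilocal, so the $E_{\nu,\theta}$ are
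principal. We may therefore choose $\epsilon$ so that $g$ is a unit. Doing
this for a basis of $\Lambda_\nu$ gives
\[
\Gbar = \prod_\nu S_\nu[\Lambda_\nu \cap \QQ_{\geq 0}^r];
\]
we write $[\lambda]$ for the monomials. By Steps 2 and 3, $G = \Gbar$ in
codimension one. As $\rho_A = \rho_G$ for each $i$, the index of $A(\theta)$
in $A$ equals that of $\Gbar(\theta)$ in $\Gbar$ for $\theta \geq 0$. By
Lemma~\ref{L:det}, $\Gbar(\theta)$ is the reflexive hull of
$\gr A(\theta)$. It is free over $S[t]$.

We apply Lemma~\ref{L:lift} to the $A(\theta)$ with
$\theta \in \frac{1}{N!}\ZZ^r$. Up to multiplication by monomials in $t$
these form a finite family, and $A(\theta)^p \subseteq A(p\theta)$. To check
the splitting hypothesis for $s t^I$, take a large power $q$ of $p$ and a
$q^{-1}$-linear map $\psi: S_\nu \to S_\nu$ with $\psi(s) = 1$. Send
$h t^I [q\lambda]$ to $\psi(h)[\lambda]$, and send all other degrees to $0$.
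This carries $\Gbar(q\theta)$ into $\Gbar(\theta)$, because
$I + q\lambda \geq q\theta$ implies $\lambda \geq \theta$ for $q$ large. It
is the required splitting. We conclude that
$\gr A(\theta) = \Gbar(\theta)$ for all these $\theta$.

After completion, the local factors $\widehat{\calO}_{Y,y}$ of $A$
correspond to the local factors of the $S_\nu$. Fix one. For $\lambda$ in a
basis of $\Lambda_\nu$, lift $[\pm\lambda]$ to $g_{\pm\lambda}$ in the
completion of $A(\pm\lambda)$. The product $g_\lambda g_{-\lambda}$ lies in
$\widehat{\calO}_{Y,y}$ and has initial form $1$, so it is a unit. Hence
$g_\lambda$ is invertible away from $D$, and has valuation exactly
$\lambda_i$ at each extension of $\ord_{t_i}$. Extend
$\lambda \mapsto g_\lambda$ multiplicatively from the basis. By normality,
$g_\lambda \in \widehat{\calO}_{Y,y}$ for $\lambda \geq 0$, and $t_i$ is a
unit times the element attached to the $i$-th basis vector of $\ZZ^r$. Lift
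regular parameters of $S_\nu$ to $u_1,\dots,u_m$. The map
\[
k\llbracket \Lambda_\nu \cap \QQ_{\geq 0}^r \rrbracket
\llbracket u_1,\dots,u_m \rrbracket \to \widehat{\calO}_{Y,y}
\]
is an isomorphism on graded rings, hence an isomorphism. This proves (b).

\emph{Step 5: the converse.}
Suppose $Y$ is standard over $x$. Give $[\lambda]$ the weight
$\langle \lambda,a' \rangle$ and $u_j$ the weight $b/q_j$. For small $b>0$,
the initial forms of the parameters of $X$ in normal form are the monomials
of the basis vectors, up to scalars, and the $u_j^{q_j}$. So this is the
spectral valuation of $v_{a',b}$. The elements
$[\lambda] \prod u_j^{i_j}$, with $\lambda \in \Lambda \cap [0,1)^r$ and
$0 \leq i_j < q_j$, form an orthogonal basis of $\widehat{\calO}_{Y,y}$ over
$\widehat{R}$. This basis is also orthogonal for $v_{a',0}$ and for each
$\ord_{t_i}$. Adding up the weights gives
$c(A,v_{a',b}) = \sum_i a'_i c_i + \ell(a)b/2$.
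\end{proof}

\begin{cor} \label{C:general point}
A general closed point of a component of $D$ is not a turning point of the
discriminant.
\end{cor}
\begin{proof}
Here $r=1$, so $\gamma_1 = c_1$ by definition. The conditions for equality
in Step 3 hold at a general point by Lemma~\ref{L:generic cone}. Step 4 then
applies.
\end{proof}

\begin{remark}
If the cover is tame along each $D_i$, then $d(D_i) = 0$. Since $d \geq 0$
and $\ell(a) \geq 0$, equality is forced in \eqref{eq:main}. We recover the
toroidal structure given by the classical lemma of Abhyankar.
\end{remark}

\begin{remark} \label{R:resolution}
Every $k$-variety is birational to a finite \'etale cover of an affine space
\cite{kedlaya-covers}, and toroidal singularities can be resolved. So by
Theorem~\ref{T:abhyankar}, a smooth proper model exists as soon as the
turning points of the single function $d$ can be removed on some normal
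crossings modification of projective space.
\end{remark}

\section{Clean covers of surfaces}
\label{sec:clean}

We end with the last question of \cite[\S 4.4]{kedlaya-swan2}, which asks
whether a clean cover has mild singularities. Throughout this section,
retain Hypothesis~\ref{H:abhyankar}, with $X$ a projective surface.

\setcounter{theorem}{0}
\begin{defn}
We recall the definitions of \cite[\S 4]{kedlaya-swan2}. Let
$b_1 \geq \cdots \geq b_N$ be the ramification breaks of the permutation
representation of the cover, as homogeneous functions of a divisorial
valuation; their sum is $\Swan$. A crossing of $D$ is not a turning point if
each $b_i(v_{a,0})$ is linear in $a \in \QQ_{\geq 0}^2$. At a smooth point
of $D$, each $b_i(v_{1,b})$ is affine for small rational $b$. Such a point
is not a turning point if the slope of $b_1 + \cdots + b_i$ is the same as
at a general point of the component, whenever $i=N$ or $b_i > b_{i+1}$ along
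the component. The cover is \emph{clean} if it has no turning points in this
sense.
\end{defn}

\subsection{Positive results}

\begin{theorem} \label{T:clean}
Suppose that the cover is clean. Suppose also that along each component of
$D$, either all residue extensions are separable, or all orbits of wild
inertia have at most $p$ elements. (The latter is automatic if $N < p^2$.)
Then $Y$ is smooth over the smooth points of $D$, and has toric
singularities over the crossings.
\end{theorem}
\begin{proof}
We have $\Swan = d$ along each component of $D$. In the first case this is
the classical conductor-discriminant formula, and in the second it is
Corollary~\ref{C:compare}.

Let $x$ be a general point of a component. It is standard by
Corollary~\ref{C:general point}. We claim that
$\Swan(v_{1,b}) = d(v_{1,b})$ for small $b$ with denominator prime to $p$.
In the first case, the graded extensions have the form
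$k[t,z] \subseteq k[t^{1/e},z]$. Their residue degrees divide the
denominator of $b$, so the classical formula applies again. In the second
case, the inertia group at $x$ equals the one along the component, so
Corollary~\ref{C:compare} applies again. Hence the general slope of $\Swan$
is $-\ell(1)$.

Now let $x$ be any point of $D$. By cleanness, $\Swan(v_{a',b})$ equals the
right side of \eqref{eq:main} at rational points near $(a,0)$. As
$\Swan \leq d$ by Corollary~\ref{C:compare}, equality holds in
\eqref{eq:main}. So $Y$ is standard over $x$.
\end{proof}

\subsection{A counterexample}

\begin{example} \label{E:clean}
Choose an integer $\alpha \geq 5$ prime to $p$, and an integer
$\beta > \alpha+1$ with $\beta \equiv 1 \pmod{p}$. Consider the
$(\ZZ/p\ZZ)^2$-cover of the $(s,z)$-plane given by
\[
y_1^p - y_1 = f_1 = s^\alpha, \qquad
y_2^p - y_2 = f_2 = (1+s^\beta)(1+z^\beta).
\]
Let $X$ be the blowup of $\PP^1 \times \PP^1$ at the $2\beta$ points where
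the zero divisor of $f_2$ meets the boundary, and let $D$ be the complement
of $\AAA^2$.

This cover is clean. Recall that the Artin--Schreier character of $g$ has
break $-v(g)$ whenever $v(g)<0$ and $\ini(g)$ is not a $p$-th power
\cite[Example~3.5.10]{kedlaya-swan1}. Take $c \in \FF_p$. At each crossing,
and at each smooth point of the two original boundary curves, $f_2 + cf_1$
is a unit divided by a monomial with an exponent equal to $\beta$. At the
remaining points of an exceptional curve $\{t=0\}$, it is Artin--Schreier
equivalent to $u/t^{\beta-1}$ plus terms with a pole of lower order, where
$u$ is a local coordinate on the curve. So its break is linear at the
crossings, and has constant slope along each component. The function $f_1$
is everywhere either regular, or a unit divided by a monomial with exponents
$\alpha$. Its break is thus equally well behaved, and it never exceeds that
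of $f_2 + cf_1$.

Now look above the point $s = \infty$, $z = 0$. The first equation defines a
smooth surface with formal coordinates $\sigma, z$, where
$y_1 = \sigma^{-\alpha}$ and
$s = \sigma^{-p}(1 - \sigma^{(p-1)\alpha})^{1/\alpha}$. With
$u = \sigma^\beta y_2 - 1$, the second equation becomes
\[
(u+1)^p - \sigma^{(p-1)\beta}(u+1) =
(1+z^\beta)\bigl((1 - \sigma^{(p-1)\alpha})^{\beta/\alpha}
+ \sigma^{p\beta}\bigr).
\]
This hypersurface has an isolated singularity at the origin, so it is normal
and gives the completed local ring of $Y$. Its weighted initial form is
\[
u^p - z^\beta + \frac{\beta}{\alpha}\,\sigma^{(p-1)\alpha},
\qquad \text{with} \qquad
\frac1p + \frac1\beta + \frac1{(p-1)\alpha} < 1.
\]
The weighted blowup therefore has a divisor of discrepancy less than $-1$.
So $Y$ is not log canonical at this point, and being Gorenstein there, it is
not rational.
\end{example}

\begin{thebibliography}{99}

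\bibitem{abbes-saito}
A. Abbes and T. Saito, Ramification of local fields with imperfect residue
fields, \textit{Amer. J. Math.} \textbf{124} (2002), 879--920.

\bibitem{fedder-watanabe}
R. Fedder and K.-i. Watanabe, A characterization of $F$-regularity in terms
of $F$-purity, in \textit{Commutative algebra (Berkeley, 1987)}, Springer,
New York, 1989, 227--245.

\bibitem{hubner-temkin}
K. H\"ubner and M. Temkin, Largeness of the wild locus, arXiv preprint
\texttt{2610.11864} (2026).

\bibitem{hyodo}
O. Hyodo, Wild ramification in the imperfect residue field case,
\textit{Adv. Stud. Pure Math.} \textbf{12} (1987), 287--314.

\bibitem{kato}
K. Kato, Class field theory, $\mathcal{D}$-modules, and ramification on
higher dimensional schemes, part I, \textit{Amer. J. Math.} \textbf{116}
(1994), 757--784.

\bibitem{kedlaya-covers}
K.S. Kedlaya, More \'etale covers of affine spaces in positive
characteristic, \textit{J. Algebraic Geom.} \textbf{14} (2005), 187--192.

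\bibitem{kedlaya-swan1}
K.S. Kedlaya, Swan conductors for $p$-adic differential modules, I: A local
construction, \textit{Algebra Number Theory} \textbf{1} (2007), 269--300.

\bibitem{kedlaya-swan2}
K.S. Kedlaya, Swan conductors for $p$-adic differential modules, II: Global
variation, \textit{J. Inst. Math. Jussieu} \textbf{10} (2011), 191--224;
arXiv \texttt{0705.0031}.

\bibitem{kuhlmann}
F.-V. Kuhlmann, Elimination of ramification I: The generalized stability
theorem, \textit{Trans. Amer. Math. Soc.} \textbf{362} (2010), 5697--5727.

\bibitem{piltant}
O. Piltant, On the Jung method in positive characteristic,
\textit{Ann. Inst. Fourier} \textbf{53} (2003), 1237--1258.

\bibitem{robinson}
A. Robinson, \textit{Complete Theories}, North-Holland, Amsterdam, 1956.

\bibitem{saito}
T. Saito, Wild ramification and the characteristic cycle of an $\ell$-adic
sheaf, \textit{J. Inst. Math. Jussieu} \textbf{8} (2009), 769--829.

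\bibitem{serre}
J.-P. Serre, \textit{Algebraic Groups and Class Fields}, Graduate Texts in
Math. 117, Springer, New York, 1988.

\bibitem{spriano}
L. Spriano, On ramification theory of monogenic extensions, in
\textit{Invitation to higher local fields}, Geom. Topol. Monogr. 3, 2000,
151--164.

\bibitem{stacks}
The Stacks Project Authors, \textit{The Stacks Project},
\texttt{https://stacks.math.columbia.edu}.

\bibitem{temkin}
M. Temkin, Metric uniformization of morphisms of Berkovich curves,
\textit{Adv. Math.} \textbf{317} (2017), 438--472.

\bibitem{xiao}
L. Xiao, On ramification filtrations and $p$-adic differential modules, I:
the equal characteristic case, \textit{Algebra Number Theory} \textbf{4}
(2010), 969--1027.

\bibitem{xiao-zhukov}
L. Xiao and I. Zhukov, Ramification of higher local fields, approaches and
questions, \textit{St. Petersburg Math. J.} \textbf{26} (2015), 695--740.

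\end{thebibliography}
\end{document}
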